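\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}

\title[Exceptional sequences up to mutation and autoequivalence]{Exceptional sequences up to mutation and autoequivalence: the case of gentle algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the full exceptional sequences in the derived category of a graded gentle algebra up to mutations, shifts and autoequivalences. Several classes can occur only when the associated surface has two marked points. In that case a greatest common divisor and a parity count form a complete invariant, and we determine its values. This decides, for every gentle algebra, the transitivity conjecture of Bondal and Polishchuk and its weak form in which autoequivalences are allowed. The weak form is false: over any field there is an algebra with five simple modules whose derived category contains infinitely many classes.
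\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field and $\mathcal D$ be a triangulated $k$-category with a full exceptional sequence of length $n$. Shifts and mutations produce new sequences from a given one, and define an action of $\Z^n\rtimes B_n$, where $B_n$ is the braid group. Bondal and Polishchuk \cite{BP} conjectured that this action is transitive. This holds for instance for path algebras of acyclic quivers \cite{CB}, for del Pezzo surfaces \cite{KO}, and for gentle algebras of genus zero \cite{CS}.

The first counterexamples are due to Chang, Haiden and Schroll \cite{CHS}, and come from gentle algebras whose surface has two marked points. More recently Nordskova \cite{No} found infinitely many orbits on a smooth projective variety, and Ouchi and Yoshida \cite{OY} used spherical twists to separate braid orbits of semiorthogonal decompositions. These results leave a natural weak form of the conjecture: \emph{any two full exceptional sequences are related by mutations, shifts and an autoequivalence of $\mathcal D$}. Orbits obtained from one another by spherical twists do not contradict it, and we will see that the smallest examples of \cite{CHS} satisfy it. The question is recalled in this form by Eliseev \cite{El}, who disproves its analogue for the lattices $K_0(\mathbb P^4)$ and $K_0(\mathbb P^6)$, using bases that do not come from exceptional objects. We know of no categorical counterexample in the literature.

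In this paper we determine all the classes when $\mathcal D$ is the derived category of a graded gentle algebra. The idea comes from Amiot's work \cite{Am} on the torus with one boundary component. There the mapping class group acts linearly on the degrees of curves, and Euclid's algorithm shows that their greatest common divisor is a complete derived invariant. In genus at least two this number is no longer a derived invariant, because the action is only affine. We observe that, when there are two marked points, the \emph{braid group} acts linearly in every genus. The greatest common divisor thus survives as an invariant of exceptional sequences, and it can vary inside a single category.

We prove that this number and a parity count form a complete invariant (Theorem \ref{thm main}), and we list the values they take (Proposition \ref{prop values}). With three or more marked points there is only one braid orbit (Theorem \ref{thm transitive}). It follows that the weak conjecture fails, with infinitely many classes, for an algebra of dimension $25$ (Corollary \ref{cor counterexample}). We also obtain the number of classes for every gentle algebra (Corollary \ref{cor all}).

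We rely on the description of exceptional sequences in \cite{CS,CHS} and on the classification of line fields in \cite{Ka,LP}. The idea that a symmetry can obstruct mutation goes back to Dugas \cite{Du}, and our invariant vanishes exactly when the line field is symmetric. Tilting mutation of gentle algebras, which is a different relation, is studied in \cite{Ni,CT}. We make no claim about derived categories of varieties.

\section{Preliminaries}

In this section we fix the terminology and state the known results that we use.

\subsection{Exceptional sequences}

Write $\Hom^*(X,Y)=\bigoplus_{\ell}\Hom(X,Y[\ell])$. A sequence $E=(E_1,\dots,E_n)$ in $\mathcal D$ is \emph{exceptional} if $\Hom^*(E_i,E_i)=k$ for all $i$ and $\Hom^*(E_j,E_i)=0$ for $i<j$. It is \emph{full} if it generates $\mathcal D$. The generator $\sigma_i$ of $B_n$ replaces $(E_i,E_{i+1})$ by $(E_{i+1},R_{E_{i+1}}E_i)$, where $R$ denotes right mutation.

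\begin{definition}
Two full exceptional sequences are \emph{mutation equivalent} if they lie in one orbit of $\Z^n\rtimes B_n$. They are \emph{equivalent} if a triangle autoequivalence sends the first to a sequence that is mutation equivalent to the second. By a \emph{class} we mean a class for this last relation.
\end{definition}

\subsection{Marked surfaces and dissections}

A \emph{marked surface} $(S,M)$ is a compact connected oriented surface of genus $g$ with $b\geq1$ boundary components, and a set $M\subset\partial S$ of $m$ points meeting each component. We put
\[n=m-\chi(S)=m+b+2g-2.\]
A line field $\eta$ on $S$ determines the partially wrapped Fukaya category $\F=\F(S,M,\eta)$ of \cite{HKK}. These categories are exactly the perfect derived categories of connected, homologically smooth and proper graded gentle algebras \cite{HKK,LP,OPS}. In particular they include $\mathcal D^b(\mod\Lambda)$ for every connected gentle algebra $\Lambda$ of finite global dimension.

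An \emph{arc} is a simple curve joining two distinct points of $M$, considered up to isotopy. An \emph{exceptional dissection} is a sequence $\Delta=(\gamma_1,\dots,\gamma_n)$ of arcs with disjoint interiors such that
\begin{itemize}
\item the arcs cut $S$ into polygons with exactly one boundary edge each;
\item if $\gamma_j$ follows $\gamma_i$ counterclockwise at a common endpoint, then $i<j$.
\end{itemize}
The braid $\sigma_i$ replaces $(\gamma_i,\gamma_{i+1})$ by $(\gamma_{i+1},\gamma')$. If the two arcs have no common endpoint then $\gamma'=\gamma_i$. If they have one, $\gamma'$ is their concatenation. If they have two, $\gamma'$ runs along $\gamma_{i+1}$, back along $\gamma_i$, and along $\gamma_{i+1}$ again.

\begin{theorem}\label{thm known}
Assume $n\geq1$.
\begin{enumerate}
\item \cite{CS}, \cite[Theorem 1.3, Corollary 1.4]{CHS} Full exceptional sequences in $\F$, up to shifts, are in $B_n$-equivariant bijection with exceptional dissections. They exist if and only if $m\geq2$.
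\item \cite{HKK} If $E$ corresponds to $\Delta$, then $A=\bigoplus_{i,j}\Hom^*(E_i,E_j)$ is a graded gentle algebra. Its arrows are the angles between consecutive arcs, and two arrows have nonzero product exactly when they are consecutive at the same marked point. There is an equivalence $\F\simeq\per A$ sending the $E_i$ to the indecomposable projective modules.
\item \cite{CS} If $g=0$, then $B_n$ acts transitively on exceptional dissections.
\item \cite[Theorem 1.2]{CHS} If $m=2$ and $n\geq4$, then it does not.
\end{enumerate}
\end{theorem}

From now on we assume $m\geq2$.

\subsection{Winding numbers}

For an oriented simple closed curve $c$, let $w(c)\in\Z$ be the number of half-turns that its tangent makes relative to $\eta$, counted positively to the left. We use two classical formulas (see \cite{HJ,LP}). If $Y$ is a subsurface whose boundary is oriented with $Y$ on the left, and $T_c$ is the Dehn twist about $c$, then
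\begin{equation}\label{eq formulas}
\sum_{c\subset\partial Y}w(c)=2\chi(Y),\qquad w(T_c\,x)=w(x)+(x\cdot c)\,w(c).
\end{equation}
Here $x\cdot c$ is the algebraic intersection number, with the appropriate sign convention.

The parity of $w(c)$ depends linearly on the class of $c$ in $H_1(S,\Z/2)$. If all winding numbers are even, then $Q(c)=w(c)/2+1$ defines a quadratic form on $H_1(S,\Z/2)$ which refines the intersection form \cite{Jo}.

\begin{definition}
The \emph{type} $t(\eta)$ is the symbol $\mathrm{odd}$ if some winding number is odd. Otherwise it is the sign, in $\{+,0,-\}$, of the sum $\sum_x(-1)^{Q(x)}$ over $x\in H_1(S,\Z/2)$.
\end{definition}

This sum is zero exactly when $Q$ is nonzero on some boundary component. If it is not zero, its sign gives the Arf invariant. The classification of line fields can therefore be stated as follows.

\begin{theorem}[\cite{Ka}, {\cite[Section 1]{LP}}]\label{thm line fields}
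\leavevmode
\begin{enumerate}
\item If $g=1$, let $\alpha,\beta$ be simple closed curves meeting once transversally and $\partial_1,\dots,\partial_b$ be the boundary components. Then
\[\gcd\big(w(\alpha),w(\beta),w(\partial_1)+2,\dots,w(\partial_b)+2\big)\]
does not depend on $\alpha$ and $\beta$.
\item If $g\geq2$, two line fields with the same type and the same winding number on each boundary component differ, up to homotopy, by a diffeomorphism fixing $\partial S$ pointwise.
\end{enumerate}
\end{theorem}

For $b=1$, the number in (1) is the invariant of \cite[Theorem 3.1]{Am}.

\section{Complete invariant in the case $m=2$}

In this section $M=\{p,q\}$. Then $n=2g+b$, with $b=1$ if $n$ is odd and $b=2$ if $n$ is even.

Let $E$ be a full exceptional sequence. Let $e_j$ be the difference between the largest and the smallest degree in which $\Hom^*(E_1,E_j)$ is nonzero. (This space is never zero, by Lemma \ref{lemma vector} below.) We define
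\[d(E)=\gcd(e_1,\dots,e_n)\geq0.\]
If $d(E)>0$, let $\rho$ be the number of $j$ such that $e_j/d(E)$ is odd, and put $r(E)=\min(\rho,n-\rho)$. If $d(E)=0$, put $r(E)=0$. Our main result is the following.

\begin{theorem}\label{thm main}
Let $m=2$, and let $E$ and $E'$ be full exceptional sequences in $\F(S,M,\eta)$. The following are equivalent:
\begin{enumerate}
\item $E$ and $E'$ are related by mutations, shifts and an autoequivalence;
\item $d(E)=d(E')$ and $r(E)=r(E')$.
\end{enumerate}
\end{theorem}

The proof is given in subsection \ref{subsection proof}. We first attach to each sequence a vector in $\Z^n$, on which the braid group acts linearly. We then find the orbits of this action, starting with odd $n$, to which the even case is reduced.

\subsection{The winding vector of a dissection}

Thicken $p$ and $q$ to small intervals of the boundary, and arrange that $\eta$ is normal to the boundary along them. We draw the arcs of a dissection $\Delta$ disjointly and normal to the boundary, and orient them from $p$ to $q$. Each of them then has an integral winding number, which satisfies the second formula of \eqref{eq formulas}. We put
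\[\delta(\Delta)=(\delta_1,\dots,\delta_n),\qquad \delta_i=w(\gamma_i).\]
A homotopy of $\eta$ changes this vector only by a \emph{translation}, that is, by a multiple of $(1,\dots,1)$.

The arcs occur in the counterclockwise order $\gamma_1,\dots,\gamma_n$ at both $p$ and $q$. So $S$ consists of two discs joined by $n$ bands, in a way that does not depend on $\Delta$. For a fixed $\Delta$, every vector of $\Z^n$ is obtained from some line field. Let $c_i$ be the simple closed curve that runs along $\gamma_{i+1}$ and returns along $\gamma_i$. The curves $c_1,\dots,c_{n-1}$ form a basis of $H_1(S,\Z)$. Consecutive ones meet once and the others are disjoint.

For $\delta\in\Z^n$ we set
\[\sigma_i\delta=(\delta_1,\dots,\delta_{i-1},\ \delta_{i+1},\ 2\delta_{i+1}-\delta_i,\ \delta_{i+2},\dots,\delta_n),\qquad s(\delta)=\sum_i(-1)^i\delta_i.\]
Let $A(\delta)$ be the graded algebra given by the quiver
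\[1\underset{y_1}{\overset{x_1}{\rightrightarrows}}2\underset{y_2}{\overset{x_2}{\rightrightarrows}}\cdots\underset{y_{n-1}}{\overset{x_{n-1}}{\rightrightarrows}}n\]
with relations $x_iy_{i+1}=y_ix_{i+1}=0$ and degrees $|x_i|=0$, $|y_i|=\delta_{i+1}-\delta_i$.

\begin{lemma}\label{lemma vector}
Let $E$ correspond to $\Delta$, and let $\delta=\delta(\Delta)$.
\begin{enumerate}
\item We have $w(c_i)=\delta_{i+1}-\delta_i$. If $n$ is even, the boundary components through $p$ and $q$ satisfy
\[w(\partial_p)=2-n-s(\delta),\qquad w(\partial_q)=2-n+s(\delta).\]
\item We have $\delta(\sigma_i\Delta)=\sigma_i\delta$.
\item After shifting its terms, $E$ has graded endomorphism algebra $A(\varepsilon\delta)$, where the sign $\varepsilon$ depends only on conventions. In particular $e_j=|\delta_j-\delta_1|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The curve $c_i$ follows $\gamma_{i+1}$, makes a left half-turn at $q$, follows $\gamma_i$ backwards, and makes a right half-turn at $p$. This gives the first formula.

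Now let $n$ be even and travel along $\partial_p$ with $S$ on the right. We follow $\gamma_n,\gamma_{n-1},\dots,\gamma_1$, alternately forwards and backwards. We make $n-1$ left half-turns between them, and one right half-turn when passing $p$. Hence $-w(\partial_p)=s(\delta)+n-2$. The value of $w(\partial_q)$ follows from \eqref{eq formulas}, since $\chi(S)=2-n$.

(2) The two discs and the bands of $\gamma_i$ and $\gamma_{i+1}$ form an annulus with core $c_i$. Let $\tau=T_{c_i}^{\pm1}$ be the twist sending $\gamma_i$ to $\gamma_{i+1}$. The new arc of $\sigma_i\Delta$ is $\tau\gamma_{i+1}$. Since $\gamma_i\cdot c_i=\gamma_{i+1}\cdot c_i$, formula \eqref{eq formulas} gives
\[w(\tau\gamma_{i+1})-w(\gamma_{i+1})=w(\tau\gamma_i)-w(\gamma_i)=\delta_{i+1}-\delta_i.\]

(3) By Theorem \ref{thm known}(2) the quiver and relations are the stated ones, with $x_i$ the angles at $p$ and $y_i$ the angles at $q$. A grading of $\gamma_i$ is a continuous real function $\theta_i$ on $\gamma_i$ such that rotating $\eta$ by $\pi\theta_i$ gives the tangent line. It is integral at both ends, and $\theta_i(q)-\theta_i(p)=\delta_i$. By the definition of degrees in \cite{HKK}, the angle from $\gamma_i$ to $\gamma_{i+1}$ at $z\in\{p,q\}$ has degree $\varepsilon(\theta_{i+1}(z)-\theta_i(z))$. Shifting $E_i$ adds an integer to $\theta_i$, so we may assume $\theta_i(p)=0$ for all $i$. We then obtain $A(\varepsilon\delta)$. For $j>1$ the space $\Hom^*(E_1,E_j)$ has a basis of two paths, of degrees $0$ and $\varepsilon(\delta_j-\delta_1)$.
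\end{proof}

For even $n$, the number $s(\delta)=\frac12(w(\partial_q)-w(\partial_p))$ is thus independent of $\Delta$. We denote it by $s(\eta)$.

\subsection{Orbits of vectors: Case of odd length}

The formula for $\sigma_i\delta$ is the Hurwitz action on tuples of reflections of the infinite dihedral group, or equivalently the Burau representation at $-1$. Closely related results can be found in \cite{AC}, and in \cite{Si,Be} for finite dihedral groups. We prove what we need directly.

The action commutes with translations. Write $\delta\approx\delta'$ if the two vectors are related by a braid and a translation. Define $d(\delta)$ and $r(\delta)$ as for sequences, using $e_j=|\delta_j-\delta_1|$. So $d(\delta)$ generates the group spanned by the differences of the entries. If $d(\delta)>0$, the entries fall into exactly two classes modulo $2d(\delta)$, and $r(\delta)$ is the size of the smaller one.

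\begin{lemma}\label{lemma invariance}
The numbers $d(\delta)$ and $r(\delta)$ are invariant under $\approx$. So is $s(\delta)$ if $n$ is even.
\end{lemma}

\begin{proof}
Invariance under translations is clear. The braids $\sigma_i^{\pm1}$ add $\pm(\delta_{i+1}-\delta_i)$ to both $\delta_i$ and $\delta_{i+1}$. So they preserve $s$ and the group spanned by the differences. Modulo $2d(\delta)$ they just exchange the two entries, so they preserve $r$.
\end{proof}

We call two equal consecutive entries a \emph{pair}.

\begin{lemma}\label{lemma moves}
The following operations can be performed by braids.
\begin{enumerate}
\item Changing three consecutive entries so that the first two form a pair.
\item Moving a pair to any position, without changing the other entries.
\item Replacing a pair $(u,u)$ by $(2v-u,2v-u)$, where $v$ is any other entry.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(a,a')$ be the successive differences of three consecutive entries. The two generators acting on these entries send $(a,a')$ to $(a,a'-a)$ and to $(a+a',a')$. They generate ${\rm SL}(2,\Z)$, so Euclid's algorithm makes $a$ equal to zero, as in \cite{Am}. This proves (1). The sequences of moves
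\begin{gather*}
(v,u,u)\mapsto(u,2u-v,u)\mapsto(u,u,v),\\
(u,u,v)\mapsto(u,v,2v-u)\mapsto(v,2v-u,2v-u)
\end{gather*}
give (2), and then (3).
\end{proof}

\begin{proposition}\label{prop odd}
Let $n$ be odd and $d=d(\delta)$. Then $\delta\approx(d,\dots,d,0,\dots,0)$, where for $d>0$ the number of entries $d$ is even and positive. Consequently $\delta\approx\delta'$ if and only if $d(\delta)=d(\delta')$ and $r(\delta)=r(\delta')$.
\end{proposition}

\begin{proof}
Applying Lemma \ref{lemma moves}(1) from left to right and then translating, we get
\[\delta\approx(u_1,u_1,\dots,u_g,u_g,0).\]
Choose such a vector with $\sum|u_i|$ minimal. By Lemma \ref{lemma moves}(3) with $v=0$, we may assume that all $u_i\geq0$. If $0<u_j<u_i$, then replacing $u_i$ by $2u_j-u_i$ decreases the sum. So all nonzero $u_i$ are equal, and their common value is $d$ by Lemma \ref{lemma invariance}. We sort the pairs by Lemma \ref{lemma moves}(2). For $d>0$, the number of entries $d$ is whichever of $r(\delta)$ and $n-r(\delta)$ is even. So the normal form depends only on $d(\delta)$ and $r(\delta)$.
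\end{proof}

\subsection{Orbits of vectors: Case of even length}

\begin{proposition}\label{prop even}
Let $n$ be even. Then $\delta\approx\delta'$ if and only if the two vectors have the same $d$, the same $r$ and the same $s$.
\end{proposition}

\begin{proof}
The condition is necessary by Lemma \ref{lemma invariance}. For the converse we bring $\delta$ to a form that depends only on $d$, $r$ and $s$. This is immediate if $d=0$ or $n=2$. Otherwise, after translating and dividing by $d$, we may assume $d=1$ and $n\geq4$. We call the first $n-1$ entries the \emph{head}.

\medskip
\textit{Step 1: We arrange that the head has parity classes of sizes $r$ and $n-1-r$.}

Braids permute the parities of the entries. So we may assume that the last entry lies in a class of size $n-r$. Since $r\geq1$ and $n-r\geq2$, both parities occur in the head. Hence the greatest common divisor $e$ of the differences in the head is odd.

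\medskip
\textit{Step 2: We arrange moreover that $e=1$.}

Apply Proposition \ref{prop odd} to the head, translating the last entry along with it. Then move a pair $(e,e)$ to the end of the head. We obtain a vector $(\dots,e,e,z)$ whose first $n-2$ entries lie in $\{0,e\}$ and take both values. As $d=1$, we have $\gcd(e,z)=1$. The braid $\sigma_{n-1}^2$ replaces the last two entries $(e,z)$ by $(2z-e,3z-2e)$, and changes no parity. The differences in the new head have greatest common divisor $\gcd(e,2z)$, which is $1$ because $e$ is odd.

\medskip
By Proposition \ref{prop odd} again, the head can now be brought to a form that depends only on $r$. The last entry is then determined by $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{subsection proof}

\begin{proof}
Let $\delta$ and $\delta'$ be the vectors of $E$ and $E'$. By Lemma \ref{lemma vector}(3) we have $d(E)=d(\delta)$ and $r(E)=r(\delta)$, and likewise for $E'$.

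$(1)\Rightarrow(2)$. The numbers $e_j$ are defined by graded morphism spaces, so shifts and autoequivalences do not change them. Mutations preserve $d$ and $r$ by Lemmas \ref{lemma vector}(2) and \ref{lemma invariance}.

$(2)\Rightarrow(1)$. If $n$ is even, then $s(\delta)=s(\eta)=s(\delta')$. So in both cases $\delta\approx\delta'$, by Proposition \ref{prop odd} or \ref{prop even}. After mutating $E$ we may assume that $\delta$ and $\delta'$ differ by a translation. After shifts, $E$ and $E'$ then have the same graded endomorphism algebra $A=A(\varepsilon\delta)$. Theorem \ref{thm known}(2) gives two equivalences $\F\simeq\per A$, which send respectively $E_i$ and $E_i'$ to the $i$-th projective module. The first followed by the inverse of the second is an autoequivalence sending $E$ to $E'$.
\end{proof}

\subsection{Values of the invariant}

In genus one the invariant is determined by the category.

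\begin{proposition}\label{prop genus one}
If $m=2$ and $g=1$, then all full exceptional sequences are equivalent.
\end{proposition}

\begin{proof}
Put $a_i=w(c_i)$, so that $d$ is the greatest common divisor of the $a_i$. If $n=3$, then $w(\partial S)=-2$ and $d=\gcd(a_1,a_2)$. If $n=4$, then $s=a_1+a_3$ and the two boundary components have $w+2=\pm s$, so $d=\gcd(a_1,a_2,s)$. In both cases $d$ is the number of Theorem \ref{thm line fields}(1), and is independent of the sequence. Suppose $d>0$. For $n=3$ we have $r=1$. For $n=4$, the number $r\in\{1,2\}$ has the parity of $s(\eta)/d$. We conclude by Theorem \ref{thm main}.
\end{proof}

In higher genus the category remembers much less. Define
\[t(d,r)=\begin{cases}\mathrm{odd}&\text{if $d$ is odd},\\
\sgn\cos\frac{(n-2r)\pi}{4}&\text{if }d\equiv2\pmod4,\\
\sgn\cos\frac{n\pi}{4}&\text{if }d\equiv0\pmod4.\end{cases}\]

\begin{lemma}\label{lemma type}
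For any exceptional dissection with vector $\delta$ we have $t(\eta)=t(d(\delta),r(\delta))$.
\end{lemma}

\begin{proof}
Since the $c_i$ generate the homology, all winding numbers are even if and only if $d$ is even. Assume this, and translate $\delta$ so that $\delta_1=0$. Identify $H_1(S,\Z/2)$ with the group of subsets of $\{1,\dots,n\}$ of even size, by $c_i\mapsto\{i,i+1\}$. The intersection form becomes $|T\cap T'|$ modulo $2$. Let $R$ be the set of $i$ such that $\delta_i/2$ is odd. Then
\[Q(T)=\tfrac12|T|+|T\cap R|\pmod 2,\]
because both sides refine the intersection form and they agree on the $c_i$. Writing $\mathrm i=\sqrt{-1}$, we get
\[\sum_{|T|\text{ even}}(-1)^{Q(T)}=\operatorname{Re}\big((1+\mathrm i)^{n-|R|}(1-\mathrm i)^{|R|}\big)=2^{n/2}\cos\frac{(n-2|R|)\pi}{4}.\]
Finally $R$ is empty if $4$ divides $d$, and $|R|\in\{r,n-r\}$ otherwise.
\end{proof}

\begin{proposition}\label{prop values}
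Let $m=2$ and $g\geq2$. The map $E\mapsto(d(E),r(E))$ is a bijection from the set of classes to the set of pairs of integers $(d,r)$ such that
\begin{enumerate}
\item $(d,r)=(0,0)$, or $d\geq1$ and $1\leq r\leq n/2$;
\item if $n$ is even, then $s(\eta)\in dr+2d\Z$;
\item $t(d,r)=t(\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map is well defined and injective by Theorem \ref{thm main}. Condition (1) is clear and (3) is Lemma \ref{lemma type}. For (2), translate $\delta$ into $(d\Z)^n$ and reduce $s(\delta)$ modulo $2d$, using that $r$ and $n-r$ have the same parity.

Conversely, let $(d,r)$ satisfy the three conditions. Let $\delta$ have its first $r$ entries equal to $d$ and the others equal to $0$. If $n$ is even, modify the last entry so that $s(\delta)=s(\eta)$. By (2) this entry then lies in $2d\Z$, and $r\leq n-2$. So in all cases $d(\delta)=d$ and $r(\delta)=r$.

Fix a dissection $\Delta$, and a line field $\eta'$ for which $\Delta$ has vector $\delta$. The fields $\eta$ and $\eta'$ have the same boundary winding numbers, by \eqref{eq formulas} for odd $n$ and by Lemma \ref{lemma vector}(1) for even $n$. They have the same type by Lemma \ref{lemma type} and (3). So Theorem \ref{thm line fields}(2) gives a diffeomorphism $\Phi$, fixing the boundary, such that $\Phi_*\eta'$ is homotopic to $\eta$. With respect to $\eta$, the dissection $\Phi(\Delta)$ has vector $\delta$ up to translation.
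\end{proof}

\section{Transitivity in the case $m\geq3$}

We now show that the examples of \cite{CHS} are the only marked surfaces with more than one braid orbit.

\begin{theorem}\label{thm transitive}
If $m\geq3$ or $n\leq3$, then $B_n$ acts transitively on the exceptional dissections of $(S,M)$.
\end{theorem}

In the dictionary of \cite{CHS}, this amounts to the transitivity of Hurwitz moves together with the fact that every mapping class is the lift of a braid along a simple covering of the disc. Lifting theorems of this kind are due to Hilden \cite{Hi}, Berstein and Edmonds \cite{BE}, and Montesinos-Amilibia and Morton \cite{MM}. We therefore claim no novelty for the topological content of this section. We give a short direct proof that covers any number of boundary components.

\subsection{Cutting along an arc}

A family of arcs with disjoint interiors is \emph{nonseparating} if its complement is connected. We use the following theorem of Harer.

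\begin{theorem}[\cite{Ha}, see also {\cite[Section 4]{Wa}}]\label{thm Harer}
Let $M=M_0\sqcup M_1$ with both parts nonempty. The simplicial complex of nonseparating families of arcs from $M_0$ to $M_1$ is $(2g+b-3)$-connected.
\end{theorem}

Let $\gamma$ be a nonseparating arc and $S_\gamma$ be the surface cut along $\gamma$. Each endpoint of $\gamma$ has two copies in $S_\gamma$. We keep the one whose sector follows $\gamma$ counterclockwise. Together with the other points of $M$, this gives a set $M_\gamma$ of $m$ points.

\begin{lemma}\label{lemma cut}
The pair $(S_\gamma,M_\gamma)$ is a marked surface whose dissections have $n-1$ arcs. Its exceptional dissections give exactly the exceptional dissections of $(S,M)$ with first term $\gamma$, compatibly with mutations of the other terms.
\end{lemma}

\begin{proof}
Each side of $\gamma$ has one kept endpoint, so every boundary component of $S_\gamma$ is marked. Also $\chi(S_\gamma)=\chi(S)+1$. Arcs of $(S_\gamma,M_\gamma)$ are arcs of $S$ that follow $\gamma$ at every common endpoint. Each boundary edge of $(S_\gamma,M_\gamma)$ is one boundary edge of $(S,M)$, possibly prolonged by a side of $\gamma$. So the conditions defining exceptional dissections correspond. A mutation takes place in a neighbourhood of the two arcs involved, so it is the same in both surfaces.
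\end{proof}

\begin{corollary}\label{cor extend}
Every nonseparating arc belongs to an exceptional dissection. If $\{\alpha,\beta\}$ is nonseparating and $\beta$ follows $\alpha$ at every common endpoint, then some exceptional dissection contains both.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lemma cut} once or twice. The cut surface still has $m\geq2$ marked points, so it has an exceptional dissection by Theorem \ref{thm known}(1).
\end{proof}

\subsection{Proof of Theorem \ref{thm transitive}}

\begin{proof}
We argue by induction on $n$. By Theorem \ref{thm known}(3) we may assume $g\geq1$.

Let $\gamma$ be a nonseparating arc. In any dissection containing it, mutations can move $\gamma$ to the first place without changing it. By Lemma \ref{lemma cut} and induction, all dissections containing $\gamma$ thus lie in one orbit $\Omega(\gamma)$. Every dissection contains a nonseparating arc, since otherwise its polygons would be glued along a tree and $S$ would be a disc. So it suffices to show that $\Omega(\gamma)$ does not depend on $\gamma$.

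\medskip
\textit{Step 1: If $\{\alpha,\beta\}$ is nonseparating, then $\Omega(\alpha)=\Omega(\beta)$.}

This follows from Corollary \ref{cor extend}, unless $\alpha$ and $\beta$ have the same endpoints $p,q$ and occur in opposite orders at $p$ and at $q$. In that case let $S'$ be the connected surface obtained by cutting along both arcs. One side of $\alpha$ and one side of $\beta$ form a whole boundary component $C$ of $S'$. The boundary edges of $S$ lie on other components, so $m-n+2=\chi(S')\leq0$. This is impossible if $m=2$ and $n\leq3$. Hence there is a third marked point $z$, and it does not lie on $C$.

Let $\kappa$ be an arc in $S'$ from $z$ to the copy of $p$ on $C$. It joins two different boundary components, so $\{\alpha,\beta,\kappa\}$ is nonseparating. It shares only one endpoint with $\alpha$ and only one with $\beta$. By Corollary \ref{cor extend} we get $\Omega(\alpha)=\Omega(\kappa)=\Omega(\beta)$.

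\medskip
\textit{Step 2: The orbit $\Omega(\gamma)$ is the same for all $\gamma$.}

Fix $p\in M$. The complex of Theorem \ref{thm Harer} for $M_0=\{p\}$ is connected, since $g\geq1$. By Step 1, the orbit $\Omega(\gamma)$ is the same for all nonseparating arcs with an endpoint at $p$. As $g\geq1$, any two marked points are joined by a nonseparating arc. So this orbit does not depend on $p$.
\end{proof}

\section{Application to the conjecture of Bondal and Polishchuk}

Let $\Lambda_n=A(0,\dots,0)$. It is an ungraded gentle algebra of dimension $n^2$ with an acyclic quiver. We have $\mathcal D^b(\mod\Lambda_n)\simeq\F(S,M,\eta)$, where $m=2$ and the projective modules form a dissection $\Delta$ with $\delta(\Delta)=0$.

\begin{corollary}\label{cor counterexample}
Let $k$ be any field and $n\geq5$. Then $\mathcal D^b(\mod\Lambda_n)$ contains infinitely many full exceptional sequences, no two of which are related by mutations, shifts and autoequivalences.
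\end{corollary}

\begin{proof}
We give an explicit family, which uses only the implication $(1)\Rightarrow(2)$ of Theorem \ref{thm main}. Since $g\geq2$, there are disjoint nonseparating closed curves $c$ and $c'$ that together bound a subsurface of genus one. Orient them so that they are homologous. Then $w(c)-w(c')=\pm4$ by \eqref{eq formulas}. Put $\Phi=T_cT_{c'}^{-1}$. For $j\geq0$ the same formulas give
\[w(\Phi^jc_i)=w(c_i)\pm4j\,(c_i\cdot c)=\pm4j\,(c_i\cdot c).\]
The integers $c_i\cdot c$ have greatest common divisor $1$, because $c$ is nonseparating and the $c_i$ generate $H_1(S,\Z)$. So the exceptional dissection $\Phi^j(\Delta)$ has $d=4j$.
\end{proof}

For $\Lambda_5$ the type is $-$, and Proposition \ref{prop values} gives the complete list of classes:
\[(0,0),\qquad(2j,1)\ \text{ for }j\geq1,\qquad(4j,2)\ \text{ for }j\geq1.\]

\begin{remark}
The Euler form does not distinguish these classes. For $\Lambda_n$ all winding numbers are even. So by Lemma \ref{lemma vector}(3), every full exceptional sequence can be shifted so that $\chi(E_i,E_j)=2$ for all $i<j$.
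\end{remark}

Putting the previous sections together, we get the answer for all gentle algebras.

\begin{corollary}\label{cor all}
Let $\F=\F(S,M,\eta)$ with $m\geq2$.
\begin{enumerate}
\item All full exceptional sequences in $\F$ are mutation equivalent if and only if $m\geq3$ or $n\leq3$.
\item If $m\geq3$ or $g\leq1$, there is one class. Otherwise the classes are those listed in Proposition \ref{prop values}.
\item There are infinitely many classes if and only if $m=2$, $g\geq2$, and all boundary components have the same winding number.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) combines Theorems \ref{thm transitive} and \ref{thm known}(4). Statement (2) then follows from Propositions \ref{prop genus one} and \ref{prop values}.

For (3), let $m=2$ and $g\geq2$. If $b=2$ and the two winding numbers differ, then $s(\eta)\neq0$. Since $d$ divides $s(\eta)$, there are finitely many classes. Otherwise $n$ is odd or $s(\eta)=0$. Take a pair $(d,r)$ satisfying the conditions of Proposition \ref{prop values}. If it is $(0,0)$, then $(4,2)$ satisfies them too, so we may assume $d>0$. Then $(3^jd,r)$ satisfies them for every $j\geq0$.
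\end{proof}

In particular, five is the smallest length for which the weak conjecture fails for a gentle algebra. We end by noting that the number of classes is arbitrary.

\begin{corollary}
For every $N\geq1$ there is a graded gentle algebra with six vertices whose perfect derived category has exactly $N$ classes of full exceptional sequences.
\end{corollary}

\begin{proof}
Take the line field given by $\delta=(1,1,0,0,0,2\cdot3^{N-1})$. Its type is odd and $s(\eta)=2\cdot3^{N-1}$. By Proposition \ref{prop values}, $d$ is an odd divisor of $s(\eta)$ and $r\leq3$ is even. So the classes are the pairs $(3^j,2)$ with $0\leq j\leq N-1$.
\end{proof}

\begin{thebibliography}{HKK}

\bibitem[AC]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem[Am]{Am} C. Amiot, \emph{The derived category of surface algebras: the case of the torus with one boundary component}, Algebr. Represent. Theory 19 (2016).

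\bibitem[Be]{Be} E. Berger, \emph{Hurwitz equivalence in dihedral groups}, Electron. J. Combin. 18 (2011).

\bibitem[BE]{BE} I. Berstein and A. Edmonds, \emph{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979).

\bibitem[BP]{BP} A. Bondal and A. Polishchuk, \emph{Homological properties of associative algebras: the method of helices}, Russian Acad. Sci. Izv. Math. 42 (1994).

\bibitem[CHS]{CHS} W. Chang, F. Haiden and S. Schroll, \emph{Braid group actions on branched coverings and full exceptional sequences}, arXiv:2301.04398.

\bibitem[CS]{CS} W. Chang and S. Schroll, \emph{Exceptional sequences in the derived category of a gentle algebra}, Selecta Math. 29 (2023).

\bibitem[CT]{CT} W. Chang and Q. Tang, \emph{Global-dimension spectra of gentle algebras}, arXiv:2611.12492.

\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Exceptional sequences of representations of quivers}, CMS Conf. Proc. 14 (1993).

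\bibitem[Du]{Du} A. Dugas, \emph{Some algebras that are not silting connected}, arXiv:1906.08348.

\bibitem[El]{El} R. Eliseev, \emph{Nontransitivity of braid group actions on exceptional bases in $K_0(\mathbb P^n)$ for $n=4,6$}, arXiv:2609.31413.

\bibitem[HKK]{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[Ha]{Ha} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem[Hi]{Hi} H. Hilden, \emph{Three-fold branched coverings of $S^3$}, Amer. J. Math. 98 (1976).

\bibitem[HJ]{HJ} S. Humphries and D. Johnson, \emph{A generalization of winding number functions on surfaces}, Proc. London Math. Soc. 58 (1989).

\bibitem[Jo]{Jo} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

\bibitem[Ka]{Ka} N. Kawazumi, \emph{The mapping class group orbits in the framings of compact surfaces}, Q. J. Math. 69 (2018).

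\bibitem[KO]{KO} S. Kuleshov and D. Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Russian Acad. Sci. Izv. Math. 44 (1995).

\bibitem[LP]{LP} Y. Lekili and A. Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. 376 (2020).

\bibitem[MM]{MM} J. M. Montesinos-Amilibia and H. Morton, \emph{Fibred links from closed braids}, Proc. London Math. Soc. 62 (1991).

\bibitem[Ni]{Ni} Z. Ni, \emph{Derived equivalent gentle algebras which are not tilting-cotilting equivalent}, arXiv:2608.22929.

\bibitem[No]{No} A. Nordskova, \emph{Disconnected ${\rm Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[OPS]{OPS} S. Opper, P.-G. Plamondon and S. Schroll, \emph{A geometric model for the derived category of gentle algebras}, arXiv:1801.09659.

\bibitem[OY]{OY} G. Ouchi and T. Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

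\bibitem[Si]{Si} C. Sia, \emph{Hurwitz equivalence in tuples of dihedral groups, dicyclic groups, and semidihedral groups}, Electron. J. Combin. 16 (2009).

\bibitem[Wa]{Wa} N. Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of Moduli, Vol. III, International Press, 2013.

\end{thebibliography}

\end{document}
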